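\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\CP}{{\mathbb{CP}}}
\newcommand{\Q}{{\mathcal Q}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\hl}{\widehat{\ell}}
\newcommand{\hla}{\widehat{\lambda}}
\newcommand{\ta}{\widetilde{a}}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\newtheorem*{Remarks}{Remarks}

\begin{document}

\title[Periodic points on monotone blow-ups]{Periodic points on monotone symplectic blow-ups of $\CP^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The monotone symplectic blow-up of $\CP^2$ at $k\le 3$ points is toric, so it has Hamiltonian diffeomorphisms with finitely many periodic points. We prove that for $4\le k\le 8$ every Hamiltonian diffeomorphism, degenerate or not, has infinitely many periodic points. Thus a closed monotone symplectic four-manifold satisfies the Conley conjecture exactly when it is not toric.
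\end{abstract}

\maketitle

\section{Quantum cohomology of monotone blow-ups of $\CP^2$}

\subsection*{Monotone blow-ups}

Let $1\le k\le 8$, and let $(M,\omega)$ be the symplectic blow-up of $\CP^2$ at $k$ points in which each exceptional divisor has one third of the area of a line. Scale $\omega$ so that $[\omega]=c_1$, and identify $\Gamma:=H_2(M;\Z)=\pi_2(M)$ with $H^2(M;\Z)$. The class $L$ of a line and the classes $E_1,\dots,E_k$ of the exceptional divisors form an orthogonal basis of $\Gamma$, and $c_1=3L-\sum E_i$. We write $m=k+3$ for the total Betti number.

\subsection*{Spheres of minimal area}

A class $E\in\Gamma$ is \emph{exceptional} if $E\cdot E=-1$ and $c_1\cdot E=1$. All areas are integers, so such a class is not a sum of two classes of positive area. Consequently it contains an embedded $J$-holomorphic sphere for every tame $J$; see \cite[Lemma 5.4]{KK}. This sphere is unique and regular, and the genus zero Gromov--Witten invariant $N_E$ equals $1$. By the adjunction inequality and the Hodge index theorem, the only other class $B$ with $c_1\cdot B=1$ and $N_B\ne0$ is $B=c_1$, for $k=8$. If $k\ge3$, the exceptional classes span $\Gamma$, and by Weyl group symmetry their sum is a positive multiple of $c_1$.

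\subsection*{The quantum product}

Let $p\ge5$ be a prime. Let $R=\F_p[\Gamma]$ be the group ring, with basis $q^A$, $A\in\Gamma$. Grade it by $\deg q^A=c_1\cdot A$, and let $R_j$ be its part of degree $j$. Let $\Q=H^*(M;R)$, with the quantum product $*$; powers are taken with respect to $*$. We give $H^{2d}$ the degree $d$, so that $\Q$ is a graded algebra. Put $\langle a,b\rangle=\int_M a*b$. For $u,v,v'\in H^2$,
\begin{equation}\label{cubic}
\langle u*v,v'\rangle=\sum_{c_1\cdot B=1}N_B\,q^B\,(B\cdot u)(B\cdot v)(B\cdot v').
\end{equation}

A \emph{character} is a ring homomorphism $\chi$ from $R$ to a field $K$. It gives a $K$-algebra $\Q_\chi=\Q\otimes_\chi K$ of dimension $m$. The \emph{generic} character is the inclusion of $R$ in its field of fractions.

\begin{Lemma}\label{field}
For the generic character, $\Q_\chi$ is a field. For some other character, $\Q_\chi$ contains an element $a\neq0$ with $a^2=0$.
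\end{Lemma}

\begin{proof}
We use the degeneration of Bayer \cite{Ba}. By \cite[Section 3]{GP}, a class $A\ne 0,E_1,\dots,E_k$ with a non-zero genus zero invariant has the form $dL-\sum\mu_iE_i$ with all $\mu_i\ge0$. If $\mu_i=0$, its invariants do not change when $E_i$ is blown down.

The product is homogeneous, so it is enough to prove both claims after setting $q^L=1$ and extending scalars to $\overline\F_p$. Put $x_i=q^{-E_i}$ and $e_i=x_iE_i$. By the divisor axiom, the contribution of a class $A$ as above to a quantum product is $x^\mu$ times a combination of $1$ and $A$. Moreover, $x^\mu A$ is a combination of $L$ and the $e_i$ with polynomial coefficients. Among the products of $L,\pt,e_1,\dots,e_k$, the class $E_i$ contributes only to $e_i*e_i$, and its contribution is $e_i$. So the span $\mathcal B_k$ of $1,L,\pt,e_1,\dots,e_k$ over $\overline\F_p[x_1,\dots,x_k]$ is a subalgebra. Modulo $x_i$, the element $e_i$ is an idempotent that annihilates $L$, $\pt$ and the other $e_j$. Hence
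\begin{equation}\label{blowdown}
\mathcal B_k/(x_i)\cong\mathcal B_{k-1}\times\overline\F_p[x_j: j\ne i].
\end{equation}
We have $\mathcal B_0=\overline\F_p[L]/(L^3-1)$. For $k=1$ and $x_1\neq0$, the class $f=L-E_1$ satisfies $f*f=E_1/x_1$, and $L*E_1=x_1$. So $\mathcal B_1[1/x_1]$ is generated by $f$, with the relation
\begin{equation}\label{quartic}
x_1f^4+f^3=1.
\end{equation}
In particular, $\operatorname{Spec}\mathcal B_1$ is an irreducible curve.

The scheme $X=\operatorname{Spec}\mathcal B_k$ is finite and flat over affine $k$-space. By \eqref{blowdown}, its fibre over the origin consists of $m$ reduced points: three from $\mathcal B_0$, and one for each $e_i$. These are smooth points of $X$, so each lies on only one irreducible component, and every component contains one of them. Over the $x_i$-axis there is an irreducible curve through the first three points and the point of $e_i$. So $X$ is irreducible. Its generic fibre is \'etale, which proves the first claim.

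The discriminant of $\mathcal B_k$ is a polynomial that does not vanish at the origin. It is not constant, because \eqref{quartic} has a double root when $f^3=4$ and $x_1f=-3/4$. So it vanishes at a point where all $x_i\ne0$. At this point the algebra is not reduced.
\end{proof}

\section{Quantum Steenrod operations}

\subsection*{The quantum connection}

Let $z$ be a variable of degree one. For $u\in H^2$ put $\partial_uq^A=(u\cdot A)q^A$. The operators $\nabla_u=z\partial_u+u\,*$ on $\Q[z]$ commute with each other.

Seidel and Wilkins \cite[Section 1]{SW} associate to $a\in\Q$ an $R[z]$-linear endomorphism $\Sigma_a$ of $\Q[z]$. It is additive in $a$, and $\Sigma_{fa}=f^p\Sigma_a$ for $f\in R$. (Their odd variable does not occur here, by parity, and their series are polynomials, for degree reasons.) Put $\St(a)=\Sigma_a(1)$. The following properties are proved there.
\begin{enumerate}
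\item[(S1)] $\Sigma_1=\mathrm{id}$ and $\Sigma_a\Sigma_b=\Sigma_{a*b}$. At $z=0$, $\Sigma_a$ is multiplication by $a^p$.
\item[(S2)] For $a\in H^*(M;\F_p)$, $\Sigma_a$ commutes with every $\nabla_u$.
\item[(S3)] For $a\in H^{2d}(M;\F_p)$, the element
$$\ta:=(-1)^dz^{-(p-1)d}\,\St(a)$$
is homogeneous of degree $d$. It equals $a$ plus terms that contain a factor $q^A$ with $c_1\cdot A>0$.
\end{enumerate}
By Gromov compactness, the classes $A$ in (S3) are represented by $J$-holomorphic stable maps, for any fixed tame $J$. So those of a given area lie in a finite set that does not depend on $p$.

We define $\Sigma_a$ for $a\in\Q_\chi$ by specializing and requiring $\Sigma_{fa}=f^p\Sigma_a$ for $f\in K$. For $a\in H^{2d}(M;K)$ the leading term of $\ta$ is then $\Fr(a)$, where $\Fr$ raises the coefficients to the power $p$. By (S3), $\St$ takes a basis of $\Q_\chi$ to a basis of $\Q_\chi((z^{-1}))$, and the determinant of this basis has degree $(p-1)m$ in $z$.

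\subsection*{Level functions}

A \emph{level function} on a finite dimensional $K$-vector space is a function $\ell$, equal to $-\infty$ at $0$ and real elsewhere, such that $\ell(fa)=\ell(a)$ for $f\in K^\times$ and $\ell(a+b)\le\max(\ell(a),\ell(b))$. It has an \emph{orthogonal basis} $b_i$, that is, one for which $\ell(\sum f_ib_i)=\max\{\ell(b_i):f_i\neq0\}$. The numbers $\ell(b_i)$ are the \emph{levels} of $\ell$. We denote their sum by $|\ell|$. On $\Q_\chi$, let $\ell_0(a)$ be the largest $d$ such that $a$ has a non-zero component in $H^{2d}$.

Let $\ell$ be a level function on $\Q_\chi$, with orthogonal basis $b_i$. Define a function $\hl$ on $\Q_\chi((z^{-1}))$ by
$$\hl\Big(\sum f_i\,\St(b_i)\Big)=\max_i\big(\deg_z f_i+p\,\ell(b_i)\big),\qquad f_i\in K((z^{-1})).$$
It does not depend on the choice of the $b_i$. A basis $y_i$ is \emph{orthogonal} for $\hl$ if $\hl(\sum f_iy_i)=\max(\deg_zf_i+\hl(y_i))$. By (S3), a homogeneous basis of $H^*(M)$ is orthogonal for $\hl_0$, and $\hl_0=d$ on $H^{2d}\smallsetminus\{0\}$. We will use the following elementary fact. If one orthogonal basis is expressed in terms of another by a matrix $P$, then the sums of their levels differ by $\deg_z\det P$.

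\subsection*{The Frobenius transform}

Define a new level function on $\Q_\chi$ by
$$(\Phi\ell)(a)=\min\{\,\hl(v)\ :\ v\in\Q_\chi[z],\ v(0)=a\,\}.$$

\begin{Lemma}\label{Phi}
\ \begin{enumerate}
\item Every $K[z]$-submodule of $\Q_\chi[z]$ has a basis that is orthogonal for $\hl$. We call such a basis \emph{reduced}. If $y_i$ is a reduced basis of $\Q_\chi[z]$, then $y_i(0)$ is an orthogonal basis for $\Phi\ell$, with the same levels.
\item If $\ell'(a*b)\le\ell(b)+c$ for all $b$, then $\widehat{\ell'}(\Sigma_av)\le\hl(v)+pc$ for all $v$. In particular, $\sup|\Phi\ell-\Phi\ell'|\le p\sup|\ell-\ell'|$. If $s$ is invertible and $\ell'(b)=\ell(s*b)$, then $(\Phi\ell')(b)=(\Phi\ell)(s^p*b)$.
\item $|\Phi\ell|=p|\ell|-(p-1)m$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Part (2) follows from (S1) and from $\hl(\St(b))=p\,\ell(b)$. It implies that $\hl-\hl_0$ is bounded, so the values of $\hl$ on non-zero polynomials form a discrete set that is bounded below. Choose a basis of the submodule for which the sum of the levels is minimal. If it were not orthogonal, there would be a cancellation of leading terms in a sum $\sum f_iz^{j_i}y_i$, with $f_i\in K^\times$ and $\min j_i=0$. Substituting this sum for a vector $y_i$ with $j_i=0$ would lower the total. The rest of (1) is immediate. For (3), compare a reduced basis with the basis $\St(b_i)$.
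\end{proof}

\section{Weight systems}\label{sec:weights}

\subsection*{Definition}

A \emph{weight system} modulo $p$ consists of a basis $a_1,\dots,a_m$ of $H^*(M;\F_p)$, with $a_i\in H^{2d_i}$, and integers $n_1,\dots,n_m$, subject to two conditions. For a character $\chi$, let $\lambda$ be the level function on $\Q_\chi$ that has the orthogonal basis $a_i$ and the levels
$$\lambda(a_i)=d_i+n_i/p.$$
We require, for every $\chi$, that
\begin{enumerate}
\item[(W1)] $\lambda(a*b)\le\lambda(a)+\ell_0(b)$ for all $a,b$;
\item[(W2)] there is an invertible $\sigma\in\Q_\chi$ with $(\Phi\lambda)(\sigma*a)=\ell_0(a)$ for all $a$.
\end{enumerate}
The definition is modelled on a Hamiltonian circle action. The $n_i$ play the role of the critical values of the moment map, $\lambda$ that of the spectral invariants of the rotation by $1/p$ of a turn, and $\sigma$ that of the Seidel element. We will not rely on this analogy.

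In this section we assume that $k\ge4$. We show that bounded weights must all be equal when $p$ is large.

\subsection*{Cubic forms that preserve exceptional classes}

Let $V=H^2(M;\overline\F_p)$. A symmetric trilinear form $T$ on $V$ is \emph{trivial} if, for some $\alpha\in V$,
$$T(u,v,v')=(\alpha\cdot u)(v\cdot v')+(\alpha\cdot v)(u\cdot v')+(\alpha\cdot v')(u\cdot v).$$
The trace of this form is $m\alpha$. We say that $T$ \emph{preserves} an exceptional class $E$ if $T(E,\nu,\nu)=0$ for every isotropic vector $\nu\in E^\perp$. A trivial form preserves every $E$.

\begin{Remark}\label{meaning}
Given a circle action on $M$, integrate the product of equivariant extensions of three classes in $H^2$. This gives a trilinear form, which is well defined up to a trivial one. If $E$ contains an invariant sphere, then the form preserves $E$, because an extension of $\nu\in E^\perp$ restricts to a constant on this sphere.
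\end{Remark}

\begin{Lemma}\label{forms}
Let $T$ be a symmetric trilinear form on $V$.
\begin{enumerate}
\item If $T$ preserves all the exceptional classes, then $T$ is trivial.
\item Let $A\in V$ with $A\cdot A\ne0$. Suppose that
$$(A\cdot u')\,T(u,v,v)=(A\cdot u)\,T(u',v,v)\quad\text{whenever } u,u'\in v^\perp.$$
Then $T$ is the sum of a trivial form and a multiple of the form $A^3(u,v,v')=(A\cdot u)(A\cdot v)(A\cdot v')$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) For each exceptional $E$, the restriction of $T(E,\cdot,\cdot)$ to $E^\perp$ is a multiple $\kappa(E)$ of the intersection form. After adding a trivial form, we may assume that all $\kappa(E_i)$ vanish and that $T(L,L,L)=0$. In the basis $L,E_1,\dots,E_k$, the only components that can be non-zero are then $\mu_i=T(E_i,E_i,L)$ and $\mu_i'=T(E_i,E_i,E_i)$. Let $i,j,l$ be distinct and let $E=L-E_i-E_j$. Evaluating $T(E,\cdot,\cdot)$ on the pairs $(E_l,E_l)$, $(L-E_i,L-E_j)$ and $(L-E_i,L-E_i)$ gives
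$$\mu_l=-\kappa(E),\qquad \mu_i+\mu_j=\kappa(E),\qquad \mu_i'=3\mu_i.$$
So any three of the $\mu_i$ have sum zero. Because $k\ge4$ and $p\neq3$, they all vanish.

(2) Let $u\perp A$. If $v\perp u$ is not a multiple of $A$, we can choose $u'\perp v$ with $A\cdot u'\neq0$, and we get $T(u,v,v)=0$. By density this holds for all $v\perp u$. Choose an orthonormal basis $f_0,\dots,f_k$ with $f_0$ proportional to $A$. Taking $u=f_i$, $i\ge1$, shows that the only components that can be non-zero are $T_{000}$, $T_{iii}$ and $T_{ii0}$. Taking $u=f_i+xf_j$ and $v=xf_i-f_j+x'f_0$ gives
$$x^2T_{iii}+xT_{jjj}+2xx'(T_{ii0}-T_{jj0})=0$$
for all $x,x'$. So $T_{iii}=0$, and $T_{ii0}$ does not depend on $i$. The claim follows.
\end{proof}

\subsection*{A normal form for the connection}

Fix a constant $C$ and a weight system with all $|n_i|\le C$. We assume that $p$ is sufficiently large in terms of $C$; in particular, $p>2C+m$. We call an expression with coefficients in $R$ \emph{bounded} if the exponents of its monomials $q^A$ lie in a finite set that depends only on $M$ and $C$.

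The elements $\ta_i$ form a basis of $\Q((z^{-1}))$ over $R((z^{-1}))$. They are orthogonal for $\hla$, and $\hla(\ta_i)=d_i+n_i$. Unless we specify a character, \emph{level} refers to $\hla$ for the generic character. Specialization can only lower the level.

\begin{Lemma}\label{transversal}
Let $u\in H^2(M;\F_p)$. The operator $\nabla_u$ raises levels by at most one. Moreover, $\nabla_u\ta_i-\widetilde{u\cup a_i}$ has level at most $\hla(\ta_i)$.
\end{Lemma}

\begin{proof}
Write $u=\sum f_j\St(a_j)$. Since $\hl_0(u)\le1$, we have $\deg_zf_j\le1-pd_j$. By (S1) and (S2),
$$\nabla_u\St(a_i)=\Sigma_{a_i}(u)=\sum_j f_j\,\St(a_i*a_j).$$
By (W1), this has level at most $1+p\lambda(a_i)$. The first claim follows by the Leibniz rule.

We have $\hl_0(u-\widetilde u)\le0$. So the same estimate shows that, up to terms of level at most $\hla(\ta_i)$, the element $\nabla_u\ta_i$ equals
$$(-1)^{d_i+1}z^{-(p-1)(d_i+1)}\,\St(a_i*u).$$
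The quantum corrections in $a_i*u$ have $\ell_0\le d_i$. They contribute terms of level at most $d_i+1+C-p\le d_i+n_i$.
\end{proof}

\begin{Lemma}\label{normal}
There exist $\beta\in H^2(M;\F_p)$ and homogeneous elements $y,w\in\Q[z]$, with $\deg w=\deg y+2$, that have the following properties. Put $\nabla'_u=\nabla_u-z(u\cdot\beta)$ and $y_u=\nabla'_uy$, and extend $u\mapsto y_u$ linearly over $R[z]$.
\begin{enumerate}
\item The elements $y,y_L,y_{E_1},\dots,y_{E_k},w$ form a basis of $\Q[z]$ over $R[z]$. It is orthogonal, with levels $0,1,\dots,1,2$.
\item In this basis,
\begin{align*}
\nabla'_uy_v&=(u\cdot v)\,w+y_{S(u,v)}+h(u,v)\,y,\\
\nabla'_uw&=y_{\rho(u)}+r(u)\,y.
\end{align*}
The coefficients of $S,h,\rho,r$ are homogeneous of degrees $1,2,2,3$, and their degrees in $z$ are at most $1,2,2,3$.
\item The form $S(u,v,v'):=S(u,v)\cdot v'$ equals $\langle u*v,v'\rangle+zT(u,v,v')$, where $T$ is symmetric, trace-free and bounded, and has coefficients in $R_0$.
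\end{enumerate}
\end{Lemma}

\begin{proof}
By (W2) and Lemma \ref{Phi}(1), for every $\chi$ a reduced basis of $\Q_\chi[z]$ has levels $0,1,\dots,1,2$, and its first vector is invertible at $z=0$.

Let $W\subset\Q[z]$ be the graded $R$-module of elements of level at most $0$. Since $\hla\ge\hl_0-C$, these have degree at most $C$ in $z$. The condition on the level says that finitely many coefficients vanish in the expansion in the basis $\ta_i$. So $W$ is the kernel of a matrix over $R$ whose size is bounded in terms of $C$. Its entries involve only the terms of (S3) with $c_1\cdot A\le 2C+4$, so they are bounded. The kernel of this matrix has dimension one for every $\chi$. Hence $W$ is a direct summand of rank one, and its formation commutes with specialization. As $R$ is a unique factorization domain, $W$ is free, on a homogeneous generator $y$.

By Cramer's rule, some non-zero multiple of $y$ is bounded. The Newton polytope of a product is the sum of the Newton polytopes of the factors. So, after multiplying $y$ by a monomial, we may assume that $y$ is bounded.

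For now let $\beta$ be arbitrary. Subtract from $\nabla'_L\nabla'_Ly$ a homogeneous $R$-linear combination of $y$ and the $y_u$, to get an element $w$ with $w(0)=y(0)*\pt$. By Lemma \ref{transversal}, the elements in (1) have levels at most $0,1,\dots,1,2$. Fix $\chi$. At $z=0$ these elements form a basis of $\Q_\chi$. So the matrix that expresses them in a reduced basis has a non-zero determinant, and by the bounds on the levels this determinant has degree zero in $z$. Thus they form a reduced basis for every $\chi$. It follows that their determinant with respect to the $a_i$ is a unit of $R$, that is, a non-zero multiple of a monomial $q^B$. This proves (1).

A change of $\beta$ changes the basis by a unitriangular matrix, so it does not change $B$. We take $\beta=B/m$ modulo $p$. The trace of the matrix of $\nabla'_u$ in our basis is then
\begin{equation}\label{trace}
\operatorname{tr}(u\,*)-mz(u\cdot\beta)+z(u\cdot B)=\operatorname{tr}(u\,*).
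\end{equation}
The basis is bounded and its determinant is a monomial, so the matrices of the $\nabla'_u$ are bounded. The bounds on their degrees in $z$ follow from Lemma \ref{transversal}. At $z=0$ they are the matrices of the quantum product in the basis $1,L,E_1,\dots,E_k,\pt$.

In particular, the coefficient of $w$ in $\nabla'_uy_v$ is $u\cdot v$. The coefficient of $w$ in $\nabla'_uw$ has the form $z(\tau\cdot u)$, with $\tau\in H^2(M;R_0)$. Replacing $w$ by $w-zy_\tau$ removes it and keeps the other properties. This proves (2).

The operators $\nabla'_u$ commute, so $S(u,v)=S(v,u)$. The coefficient of $w$ in $\nabla'_{v'}\nabla'_uy_v$ is $S(u,v,v')$, which is therefore symmetric. By \eqref{trace}, $T$ is trace-free.
\end{proof}

Compare the remaining coefficients in $\nabla'_{u'}\nabla'_uy_v=\nabla'_u\nabla'_{u'}y_v$. We find that the two expressions
\begin{gather}
z\partial_{u'}S(u,v,v')+S(u,v)\cdot S(u',v')+(u\cdot v)(\rho(u')\cdot v')+h(u,v)(u'\cdot v'),\label{flat1}\\
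(u\cdot v)\,r(u')+h(u',S(u,v))+z\partial_{u'}h(u,v)\label{flat2}
\end{gather}
are symmetric in $u$ and $u'$. By linearity this holds for all vectors in $V$. Equations of this type are the Gauss--Codazzi equations of projective differential geometry; compare \cite{SY}.

\subsection*{The exceptional classes are preserved}

\begin{Lemma}\label{Tzero}
The form $T$ vanishes.
\end{Lemma}

\begin{proof}
Write $T=\sum q^AT_A$, where $c_1\cdot A=0$. Take $v'=v$ and $u,u'\perp v$ in \eqref{flat1}. Only the derivative terms survive. They show that $T_A$ satisfies the identity of Lemma \ref{forms}(2).

Next, let $v\cdot v=v\cdot v'=v'\cdot v'=0$, and take $u=v$ and $u'=v'$ in \eqref{flat1}. The terms with $\rho$ and $h$ drop out. Consider the coefficient of $z^1$. By \eqref{cubic}, the derivative terms cancel, and what remains is
\begin{equation}\label{Gauss}
\sum_{A,\ c_1\cdot B=1}N_B\,q^{A+B}\,T_A(B,\nu_B,\nu_B)=0,\qquad \nu_B=(B\cdot v)v'-(B\cdot v')v.
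\end{equation}
The vector $\nu_B$ is isotropic and orthogonal to $B$, so trivial forms $T_A$ do not contribute. If $E$ is exceptional, every isotropic $\nu\in E^\perp$ arises as $\nu_E$. Indeed, for $\nu\ne0$ the isotropic vectors of $\nu^\perp$ span $\nu^\perp$, and $E$ is not a multiple of $\nu$. So we can take $v'=\nu$ and $E\cdot v=1$.

Let $\mathcal S$ be the set of $A$ for which $T_A$ is not trivial. Suppose that it is not empty. The intersection form is negative definite on $c_1^\perp$. Choose $A\in\mathcal S$ with $-A\cdot A$ maximal.

If $A=0$, then $\mathcal S=\{0\}$. The coefficient of $q^E$ in \eqref{Gauss} shows that $T_0$ preserves $E$, for every exceptional $E$. This contradicts Lemma \ref{forms}(1).

Let $A\ne0$. The function $B\mapsto-A\cdot B$ attains its maximum on $\mathcal S$ only at $A$. Let $E$ maximize it among the classes with $c_1\cdot B=1$ and $N_B\ne0$. The exceptional classes span $\Gamma$ and their sum is orthogonal to $A$, so this maximum is positive. Hence $E$ is exceptional and $A\cdot E\neq0$. The coefficient of $q^{A+E}$ in \eqref{Gauss} is $T_A(E,\nu_E,\nu_E)$, so $T_A$ preserves $E$.

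Because $T$ is bounded and $p$ is large, the integers $A\cdot A$ and $A\cdot E$ are non-zero modulo $p$. By Lemma \ref{forms}(2), the form $A^3$ preserves $E$. This means that $A$ is orthogonal to the isotropic vectors of $E^\perp$, which span $E^\perp$. So $A$ is a non-zero multiple of $E$ in $V$. This is impossible, since $c_1\cdot A=0$ and $c_1\cdot E=1$.

Thus every $T_A$ is trivial. It is also trace-free, so it is zero.
\end{proof}

\begin{Lemma}\label{rigid}
Let $k\ge4$. For every $C$ and every sufficiently large prime $p$, a weight system modulo $p$ with $|n_i|\le C$ has $n_1=\dots=n_m$.
\end{Lemma}

\begin{proof}
Let $h_0$ and $\rho_0$ be the coefficients of $z^2$ in $h$ and $\rho$. By \eqref{flat1} and Lemma \ref{Tzero}, the expression
$$(u\cdot v)(\rho_0(u')\cdot v')+h_0(u,v)(u'\cdot v')$$
is symmetric in $u,u'$. Substitute vectors from the orthogonal basis $L,E_1,\dots,E_k$: first with $u=v$ different from $u'$ and $v'$, and then with $u'=v'$ different from $u$ and $v$. We get $h_0(u,v)=\kappa\,u\cdot v$ and $\rho_0(u)=-\kappa u$, for some $\kappa\in R_0$. After replacing $w$ by $w+\kappa z^2y$, we have $h_0=0$ and $\rho_0=0$. By \eqref{flat2}, the coefficient of $z^3$ in $r$ then vanishes too.

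Let $n=\deg y$. Let $G$ be the space of homogeneous elements of $\Q((z^{-1}))$ of degree $n$ and level at most $0$, modulo those of negative level. By Lemma \ref{transversal}, the operator $\Theta=z^{-1}\nabla'_{c_1}$ acts on $G$. We compute it in two bases.

First, $G$ is free over $R_0$ on $y$, the elements $z^{-1}y_L, z^{-1}y_{E_i}$, and $z^{-2}w$. The derivation $\partial_{c_1}$ vanishes on $R_0$. By what we have shown, $\Theta$ takes $y$ to $z^{-1}y_{c_1}$, takes $z^{-1}y_v$ to $(c_1\cdot v)z^{-2}w$, and takes $z^{-2}w$ to zero. So $\Theta$ is nilpotent.

Second,
$$G=\bigoplus_i R_{n+n_i}\cdot z^{-d_i-n_i}\,\ta_i .$$
By Lemma \ref{transversal}, $\Theta$ acts on the $i$th summand as the scalar $n+n_i-c_1\cdot\beta$, plus a map to summands with larger $d_j$. So these scalars vanish modulo $p$. Since $p>2C$, the $n_i$ are equal.
\end{proof}

\section{Periodic points on monotone four-manifolds}

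We can now state the main theorem. A symplectic manifold is \emph{monotone} if $c_1$ is a positive multiple of $[\omega]$.

\begin{Theorem}\label{main}
\ \begin{enumerate}
\item Every Hamiltonian diffeomorphism of the monotone blow-up of $\CP^2$ at $k$ points, $4\le k\le8$, has infinitely many periodic points.
\item For a closed connected monotone symplectic four-manifold, the following are equivalent: it has a Hamiltonian diffeomorphism with finitely many periodic points; it has a non-trivial Hamiltonian circle action; it is toric.
\end{enumerate}
\end{Theorem}

\begin{Remarks}
\ \begin{enumerate}
\item The \emph{Conley conjecture} for a closed symplectic manifold asserts that each of its Hamiltonian diffeomorphisms has infinitely many periodic points. Hingston \cite{Hi} proved it for tori, and Ginzburg \cite{Gi} for symplectically aspherical manifolds. Ginzburg and G\"urel \cite{GG2} showed that it can fail only if some spherical class has positive area and positive Chern number. This covers the case $c_1=\kappa[\omega]$ with $\kappa\le0$. Theorem \ref{main} decides the remaining case, $\kappa>0$, in dimension four. It is observed in \cite{CGG1,LRS} that the known counterexamples all live on manifolds with circle actions. Part (2) shows that, for monotone four-manifolds, there are no others.

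\item The closest earlier results concern pseudo-rotations, whose iterates have the minimal number of fixed points, counted homologically. Shelukhin \cite{Sh2} and \c{C}ineli, Ginzburg and G\"urel \cite{CGG2} showed that a pseudo-rotation forces the quantum Steenrod square of the point class to differ from the classical one. Bai, Shelukhin, Wilkins and Xu \cite{BSWX} extended this to all primes and all closed symplectic manifolds. Seidel and Wilkins \cite[Example 1.7]{SW} deduced that the cubic surface, $k=6$, has no pseudo-rotation over $\F_2$. This criterion applies when certain counts of rational curves vanish. Our obstruction comes instead from an excess of exceptional spheres, and it needs no hypothesis on the fixed points.

\item One step of the proof resembles the argument of Karshon and Kessler \cite{KK}, who proved that the manifolds in part (1) have no circle action. They note that an exceptional sphere of minimal area persists for every almost complex structure, so that every action preserves it, and that there is no room for too many invariant spheres. A diffeomorphism of infinite order need not preserve any almost complex structure. Here, minimality of the area isolates the exceptional classes in the first order term \eqref{cubic} of the quantum connection. Flatness then forces them to be preserved in the sense of Remark \ref{meaning}, and Lemma \ref{forms}(1) gives the same threshold, $k=4$.
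\end{enumerate}
\end{Remarks}

\section{Floer homology}

It remains to produce a weight system from a Hamiltonian diffeomorphism with finitely many periodic points. We first collect the results from Floer theory that we need. Our conventions for the action and the index are those of \cite{Sh1}, except that $[\omega]=c_1$. We write $H^{\#t}$, $t\in\Z$, for the $t$th iterate of a Hamiltonian $H$, and $\overline H=H^{\#(-1)}$.

\subsection*{Twisted coefficients}

We use the local system on the loop space whose monodromy along $A\in\Gamma$ is $q^A$, or $\chi(q^A)$. In other words, we fix cappings of the orbits, and we weight each Floer solution by the class of the closed surface that it forms with these cappings. Twistings of this kind appear in \cite{Us,BX1}.

Most of the references below treat the case $\chi(q^A)=1$. The statements that we quote hold for every $\chi$, with the same proofs, for three reasons. Each identity between maps comes from the ends of one dimensional moduli spaces, and the class is constant on each component of such a space. The energy estimates do not involve the weights. Finally, local Floer homology and the leading part of the equivariant pants product count solutions that stay close to an orbit. These have class zero if we cap the iterate of an orbit by the iterate of its capping. The product is shown to be invertible by means of this leading part.

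\subsection*{Spectral invariants}

The PSS map identifies $\Q_\chi$ with the Floer homology of $H$ in the degree of the unit; here a class in $H^{2d}$ is recapped so as to raise its action by $d$. The spectral invariant $c(\cdot,H)$ is then a level function on $\Q_\chi$. It depends continuously on $H$, takes values in the action spectrum, and satisfies $c(\cdot,0)=\ell_0$ and
\begin{gather}
c(a*b,H\#H')\le c(a,H)+c(b,H'),\label{triangle}\\
c(b,\overline H)=\max\{2-c(a,H):\langle a,b\rangle\ne0\}.\label{duality}
\end{gather}
See \cite{EP,MS,Us}. The finite bars in the barcode of $H$ have length at most $c(1,H)+c(1,\overline H)$; see \cite{KS}.

We recall the usual displacement argument. Suppose that the time-one map of $H$ is not the identity. It displaces a ball. Let $F\ge0$ be a non-zero $C^2$-small function supported in this ball, so that $c(1,F)=\max F>0$. The spectrum of $H\#\tau F$ is nowhere dense and does not depend on $\tau$. So $c(s,H\#F)=c(s,H)$, and \eqref{triangle} gives
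\begin{equation}\label{nondeg}
c(s,H)+c(s^{-1},\overline H)\ge c(1,F)>0\quad\text{for every invertible } s.
\end{equation}

\subsection*{Isolated fixed points}

Suppose that the time-one map $\varphi$ of $H$ has finitely many fixed points. The endpoints of the bars are the actions $\mathcal A(\bar x)$ of the capped orbits, with multiplicities given by the local Floer homology. Counting bars up to recapping, we have
\begin{equation}\label{count}
\sum_x\dim HF^{\loc}(\varphi,x)=m+2\cdot\#\{\text{finite bars}\}.
\end{equation}
The local groups do not depend on $\chi$, apart from extension of scalars. If $HF^{\loc}(\bar x)$ is non-zero in the degree of the unit, then the mean index $\Delta(\bar x)$ lies in $[0,4]$. The number $\mathcal A(\bar x)-\frac12\Delta(\bar x)$ does not depend on the capping, and it is homogeneous under iteration. For these facts see \cite{Sh1}. If no eigenvalue of $d\varphi_x$ is a root of unity other than $1$, and $x$ is an isolated fixed point of every iterate, then $\dim HF^{\loc}(\varphi^t,x)$ does not depend on $t\ge1$; see \cite{GG1}.

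\subsection*{The equivariant pants product}

Let $H$ and $H^{\#p}$ be non-degenerate. The following results are due to Seidel \cite{Se} and Wilkins \cite{Wi} for $p=2$. For odd $p$ see Shelukhin and Zhao \cite{SZ}, Shelukhin \cite{Sh1}, and Bai and Xu \cite{BX2}; see also the account in \cite{BSWX}.
\begin{enumerate}
\item[(E1)] The $\Z/p$-equivariant Floer complex of $H^{\#p}$ is the tensor product of $CF(H^{\#p})$ with $H^*(B\Z/p;\F_p)$. Its differential is linear over the polynomial generator and does not raise the action. It is the Floer differential plus terms that raise the degree in $H^*(B\Z/p)$. There is an equivariant PSS equivalence, which changes the action by a bounded amount and reduces to the ordinary one. It identifies the cohomology in the degree of the unit with $\Q_\chi[z]$. Here $z$ is the polynomial generator followed by the recapping that restores the degree, so $z$ raises the action by one.
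\item[(E2)] Inverting $z$, and completing in the direction of decreasing action, gives the Tate complex. The pants product is a map to this complex from the Tate complex of $CF(H)^{\otimes p}$. It does not raise the action, and it induces an isomorphism in every action window.
\item[(E3)] The pants product takes $\mathrm{PSS}(a)^{\otimes p}$ to the equivariant PSS image of $\St(a)$.
\end{enumerate}
As an algebraic consequence of (E2), Shelukhin \cite[Theorem D]{Sh1} obtains the inequality
\begin{equation}\label{Smith}
p\,\beta_{\mathrm{tot}}(\varphi)\le\beta_{\mathrm{tot}}(\varphi^p)
\end{equation}
whenever $\varphi^p$ has finitely many fixed points. Here $\beta_{\mathrm{tot}}$ is the total length of the finite bars, over a field of characteristic $p$.

\subsection*{Finitely many periodic points}

From now on, suppose that $\varphi$ has finitely many periodic points. After passing to an iterate, we may assume that they are all fixed, and that no eigenvalue at a fixed point is a root of unity other than $1$. For a fixed point $x$ put $\delta_x=\frac12\Delta(\bar x)\in\R/\Z$. Passing to a further iterate, we may assume that the closure $\mathbb T$ of the multiples of the vector $\delta=(\delta_x)$ is a connected torus. For $t\in\Z$ put
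$$\ell_t=c(\cdot,H^{\#t}).$$

\begin{Lemma}\label{levels}
After adding a constant to $H$, the following hold for all $t$, all $p\ge5$ and all $\chi$.
\begin{enumerate}
\item The barcode of $\varphi^t$ has no finite bars.
\item The levels of $\ell_t$ do not depend on $p$ or $\chi$. Each of them lies in $[0,2]$ and is congruent modulo $1$ to some $t\delta_x$.
\item For each $c\in\R$ there is a direct summand of the $R$-module $\Q$ that specializes to $\{\ell_t<c\}$ for every $\chi$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The arguments for (1) are those of \cite{EP} and \cite{Sh1}. Let $\chi$ be generic and let $t\ne0$. By Lemma \ref{field} and \eqref{triangle}, for non-zero $a$ and $b$ we have
\begin{equation}\label{spread}
\ell_t(a)\le\ell_t(b)+\ell_0(a*b^{-1})\le\ell_t(b)+2.
\end{equation}
With \eqref{duality}, this gives $\ell_t(1)+\ell_{-t}(1)\le4$. So the finite bars have length at most $4$. By \eqref{count}, their number does not depend on $t$. Thus $\beta_{\mathrm{tot}}(\varphi^t)$ is bounded, and by \eqref{Smith} it is zero. The left side of \eqref{count} does not depend on $\chi$, so (1) holds for every $\chi$.

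It follows that the levels of $\ell_t$ are the actions of the capped orbits, counted with the dimensions of their local Floer homology in the degree of the unit. Over the rationals these dimensions can only be smaller than over $\F_p$, while the left side of \eqref{count} is still at least $m$. So they do not depend on $p$.

Let $t>0$. Each $x$ with $HF^{\loc}(\varphi,x)\neq0$ contributes levels of the form
$$t\big(\mathcal A(\bar x)-\tfrac12\Delta(\bar x)\big)+\epsilon,\qquad \epsilon\in[0,2],\quad\epsilon\equiv t\delta_x .$$
Letting $t\to\infty$ in \eqref{spread}, we see that $\mathcal A-\frac12\Delta$ takes the same value at all these points. We add a constant to $H$ to make this value zero. This proves (2) for $t>0$, and \eqref{duality} gives it for $t<0$.

For (3), we may assume that $c$ is not in the spectrum. Consider the part of action less than $c$ in the Floer complex over $R$ of a small non-degenerate perturbation. It is free of finite rank in each degree, and the dimensions of its homology do not depend on $\chi$. So its differentials have constant rank, and its homology is projective and commutes with specialization. By (1), the map from this homology to $\Q$ is injective for every $\chi$. So its image is a direct summand.
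\end{proof}

\begin{Lemma}\label{Frobenius}
For all $t$, $p$ and $\chi$, we have $\ell_{pt}=\Phi\ell_t$ and $|\ell_t|=m$.
\end{Lemma}

\begin{proof}
Let $\eta>0$ be small. Choose $H'$ so close to $H^{\#t}$ that the finite bars of $H'^{\#p}$ are shorter than $\eta$, with $H'$ and $H'^{\#p}$ non-degenerate. Put $\ell=c(\cdot,H')$ and $\ell'=c(\cdot,H'^{\#p})$.

The complex $CF(H')$ is the orthogonal sum of its homology and an acyclic complex. So, if $b_i$ is an orthogonal basis for $\ell$, the classes $\mathrm{PSS}(b_i)^{\otimes p}$ form an orthogonal basis of the Tate cohomology of $CF(H')^{\otimes p}$, with levels $p\,\ell(b_i)$. By (E2) and (E3), the spectral invariant of the Tate complex of $H'^{\#p}$ is therefore the function $\hl$ on $\Q_\chi((z^{-1}))$.

In the same way, $CF(H'^{\#p})$ is the orthogonal sum of its homology and a complex with a contraction that raises the action by at most $\eta$. As in \cite{Sh1,BSWX}, we use the homological perturbation lemma to transfer the equivariant differential to the homology. A term of the perturbation series that contains the contraction $j$ times raises the action by at most $j\eta$. It also raises the degree in $H^*(B\Z/p)$ by at least $j-1$. By monotonicity, the action of each generator differs from half its Conley--Zehnder index by a bounded amount, uniformly in $H'$. So a non-zero term raises the action by at least $j/2-\mathrm{const}$. Hence $j$ is bounded. The series are finite, and the resulting maps and homotopies raise the action by $O(\eta)$.

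By (E1), the transferred complex has the same rank as its cohomology, so its differential is zero. We obtain a basis $y_i$ of $\Q_\chi[z]$ such that $y_i(0)$ is an orthogonal basis for $\ell'$ and
$$\hl\Big(\sum f_iy_i\Big)=\max_i\big(\deg_zf_i+\ell'(y_i(0))\big)+O(\eta).$$
Thus $\Phi\ell=\ell'+O(\eta)$. Letting $H'$ tend to $H^{\#t}$ gives the first claim.

By Lemma \ref{Phi}(3), $|\ell_{pt}|-m=p(|\ell_t|-m)$. These numbers are bounded, by Lemma \ref{levels}(2), so they vanish.
\end{proof}

The iteration of $\Phi$ is reminiscent of the Higgs--de Rham flow of \cite{LSZ}, and the end of the next proof is a semistability argument in that spirit.

\section{Proof of the main theorem}

We keep the diffeomorphism $\varphi$ of the previous section. As in \cite{GG3,CGG1}, we look at iterates whose mean indices are almost integers. Put
$$\|t\|=\max_x\operatorname{dist}(t\delta_x,\Z).$$
Each level of $\ell_t$ is within $\|t\|$ of $0$, $1$ or $2$.

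\begin{Lemma}\label{unit}
For each prime $p>\max(m,3)$ there is an $\eta>0$ with the following property. If $t=5t'$ and $\|t'\|<\eta$, then there is an invertible $s\in\Q$ such that $\ell_t(s)\le\|t\|$ and $\ell_{-t}(s^{-1})\le\|t\|$ for every $\chi$.
\end{Lemma}

\begin{proof}
If $\|j\|$ is small, let $r(j)$ be the number of levels of $\ell_j$ near $0$. Since $|\ell_j|=m$, this is also the number of levels near $2$. By \eqref{duality}, $r(-j)=r(j)$.

We first show that $r(t)\ge1$. By Lemma \ref{levels}(2), we may work with the prime $5$ for this purpose. If $r(t')\ge1$, take the generic character and an element $b\neq0$ with $\ell_{t'}(b)\le\eta$. Then $b^5\ne0$ and $\ell_t(b^5)\le5\eta$.

So suppose that $r(t')=r(t)=0$. Then all the levels of $\ell_{t'}$ and $\ell_t$ are within $5\eta$ of $1$. By Lemma \ref{field}, choose $\chi$ and $a\ne0$ with $a^2=0$. Multiplication by $a$ raises $\ell_{t'}$ by at most $2\eta$, so $\Sigma_a$ raises $\hl_{t'}$ by at most $10\eta$. By Lemma \ref{Frobenius}, a reduced basis for $\hl_{t'}$ has the levels of $\ell_t$. So the matrix of $\Sigma_a$ in this basis does not depend on $z$. At $z=0$ it is multiplication by $a^5=0$. Hence $\St(a)=0$, which contradicts (S3).

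Return to the prime $p$, and take the generic character. If $b$ and $b'$ have levels near $0$ for $\ell_t$ and $\ell_{-t}$, then $b*b'$ is a scalar, by \eqref{triangle}. Since $\Q_\chi$ is a field, $r(t)=1$. Taking $p$th powers shows in the same way that $r(pt)=1$. By Lemma \ref{levels}(3), the sets $\{\ell_t<\frac12\}$ and $\{\ell_{-t}<\frac12\}$ come from direct summands of $\Q$ of rank one. These are free. Let $s$ and $s'$ be generators. Then $s*s'=f\cdot1$, with $f\in R$. It remains to show that $\chi(f)\neq0$ for every $\chi$.

Suppose that $\chi(f)=0$, and work in $\Q_\chi$. The element $\St(s)\neq0$ has $\hl_t\le p\|t\|$. So it is a constant multiple of the lowest vector of a reduced basis, and its value $s^p$ at $z=0$ is non-zero. Likewise $s'^p\ne0$. Write $\Q_\chi=I\times I'$, where $s$ is invertible on $I$ and nilpotent on $I'$. Then $s^p\in I$ and $s'^p\in I'$.

By \eqref{triangle}, the hyperplane $\{\ell_{pt}<\frac32\}$ is orthogonal to $s'^p$. So it equals $(s'^p)^\perp$, and it contains $I$. As $I$ contains $s^p$, we get
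$$\big|\ell_{pt}|_I\big|\le\dim I-1+mp\|t\|.$$
In the same way, $\big|\ell_{-pt}|_{I'}\big|\le\dim I'-1+mp\|t\|$.

Let $e$ be the unit of $I$. By (S1), $\Q_\chi[z]$ is the direct sum of the images $U$ of $\Sigma_e$ and $U'$ of $\Sigma_{1-e}$. These contain $\St(I)$ and $\St(I')$. Let $\gamma$ be the degree of the determinant that expresses $\St$ of a basis of $I$ in terms of a basis of $U$. Define $\gamma'$ similarly, so that $\gamma+\gamma'=(p-1)m$. The levels of $\ell_{p^2t}$ are non-negative, so $\hl_{pt}\ge0$ on non-zero polynomials. Comparing a reduced basis of $U$ with $\St$ of an orthogonal basis of $I$ therefore gives $\gamma\le p\,\big|\ell_{pt}|_I\big|$. Likewise $\gamma'\le p\,\big|\ell_{-pt}|_{I'}\big|$. Adding, we get
$$(p-1)m\le p(m-2)+2mp^2\|t\|.$$
Since $p>m$, this is false when $\eta$ is small.
\end{proof}

\begin{Lemma}\label{exists}
There is a constant $C$ such that, for every sufficiently large prime $p$, there is a weight system modulo $p$ whose weights satisfy $|n_i|\le C$ and are not all equal.
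\end{Lemma}

\begin{proof}
Choose an integer vector $\xi$ tangent to $\mathbb T$ such that $\xi_x\ne0$ whenever $\delta_x\ne0$. Put $C=5\max|\xi_x|$, and let $p>2C+m+2$. Let $N$ be a large multiple of $p^2$. The sign $\approx$ will mean equality up to an error that tends to zero as $N\to\infty$, uniformly in the argument and in $\chi$.

Choose $t'>0$ such that $t'\delta$ is within $1/(5N^2)$ of $\xi/N$ in each coordinate, and put $t=5t'$. For $0\le j\le N$, the point $jt\delta$ is within $1/N$ of $5j\xi/N$. Take $s$ as in Lemma \ref{unit}, and put
$$\lambda_j(a)=\ell_{jt}(s^j*a).$$
Then $\lambda_0=\ell_0$. By \eqref{triangle} and Lemmas \ref{Phi}(2) and \ref{Frobenius},
\begin{equation}\label{lambdas}
\begin{gathered}
|\lambda_{j+1}(a)-\lambda_j(a)|\le(C+1)/N,\qquad \lambda_{pj}=\Phi\lambda_j,\\
\lambda_j(a*b)\le\lambda_j(a)+\ell_0(b).
\end{gathered}
\end{equation}

Let $N/p^2\le j\le N/p$ and $a\ne0$. By Lemma \ref{levels}(2), $\lambda_j(a)\approx d+nj/N$ for some integers $d$ and $n$ with $|n|\le C$. For different pairs $(d,n)$ these numbers are at least $1/p^2$ apart. So the first inequality in \eqref{lambdas} shows that, for large $N$, the pair $(d,n)$ does not depend on $j$, and that $d=\ell_0(a)$. We obtain two level functions,
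$$\lambda(a)=d+n/p\approx\lambda_{N/p}(a),\qquad\lambda'(a)=d+n/p^2\approx\lambda_{N/p^2}(a).$$
They have a common orthogonal basis $a_i$. Subtracting components of lower degree, we may assume that $a_i\in H^{2d_i}(M;K)$. Write $\lambda(a_i)=d_i+n_i/p$.

We claim that the $a_i$ can be chosen over $\F_p$. The basis $\ta_i$ is orthogonal for $\widehat{\lambda'}$, with levels $d_i+n_i/p$. By (S3), $\ta_i-\Fr(a_i)$ has $\hl_0\le d_i-1$, so its level is at most $d_i-1+C/p$. This is less than the level of $\ta_i$. Hence the vectors $\Fr(a_i)$ form a reduced basis, and they are orthogonal for $\Phi\lambda'$, with levels $d_i+n_i/p$. By \eqref{lambdas}, $\Phi\lambda'\approx\lambda$. Both functions take values in $\frac1p\Z$, so they are equal. Thus each subspace in the flag that $\lambda$ defines on $H^2(M;K)$ is stable under $\Fr$. The entries of its reduced row echelon basis then satisfy $f^p=f$, which proves the claim.

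Make this choice for the generic character. By Lemma \ref{levels}(3), and because $s$ is invertible in $\Q$, the same basis and the same $n_i$ describe $\lambda$ for every $\chi$.

The last inequality in \eqref{lambdas} gives (W1), again because the values lie in $\frac1p\Z$. For (W2), note that $\|Nt'\|\approx0$. By Lemma \ref{unit} and \eqref{triangle}, there is an invertible $s_1$ with $\ell_{Nt}(s_1*a)\approx\ell_0(a)$. Since $\Phi\lambda\approx\lambda_N$, the element $\sigma=s^{-N}*s_1$ satisfies $(\Phi\lambda)(\sigma*a)\approx\ell_0(a)$. Both sides are integers, so they are equal.

Finally, put $j=N/p$. Since $|\lambda_j|=m$, we have $\sum n_i=0$. So if the weights are all equal, they are zero. Each level of $\lambda_j$ is congruent to some $jt\delta_x\approx5\xi_x/p$. This forces $\xi_x=0$, and hence $\delta_x=0$. So the levels of $\lambda_j$ are integers, and $\lambda_j=\ell_0$. Thus $\ell_{jt}(s^j)=0$, and \eqref{duality} gives $\ell_{-jt}(s^{-j})=0$. By \eqref{nondeg}, $\varphi^{jt}$ is the identity. This is impossible, because $\varphi$ has finitely many periodic points.
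\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $k\ge4$. If some Hamiltonian diffeomorphism had finitely many periodic points, Lemmas \ref{exists} and \ref{rigid} would contradict each other for large $p$. This proves part (1).

Up to scaling, a closed connected monotone symplectic four-manifold is symplectomorphic to $\CP^2$, to $S^2\times S^2$ with factors of equal area, or to one of the manifolds $M$ with $1\le k\le8$; see \cite{Sa} and the references there. The first two are toric, and so is $M$ for $k\le3$. On a toric manifold, an element that generates a dense subgroup of the torus has no periodic points other than the finitely many fixed points of the torus. So in these cases all three properties in part (2) hold. For $k\ge4$ the first property fails by part (1), and the other two fail by \cite[Theorem 4.1]{KK}, applied to blow-ups of size $1/3$.
\end{proof}

\begin{Remark}
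Monotonicity is used in an essential way, to tie the action to the mean index and to get the bound \eqref{spread} from a single field. The argument does not decide whether the Conley conjecture holds for the non-monotone blow-ups in \cite{KK} that have no circle action.
\end{Remark}

\end{document}
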